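\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\hgt}{\mathrm{ht}}\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\B}{\mathcal B}\newcommand{\m}{\mathbf m}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}

\begin{document}
\title{Functoriality for Siegel modular forms of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL(4,\A)$ of symplectic type, such as the transfer of a non-lift paramodular newform. We show that $L(s,\pi,r)$ is meromorphic and satisfies its functional equation for every representation $r$ of $\Sp(4,\C)$. If the Satake parameters of $\pi$ satisfy no algebraic relation on a set of primes of positive density, then the transfer $r(\pi)$ exists and is cuspidal for every irreducible $r$.
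\end{abstract}
\maketitle

\section{Introduction}
In 1970, Langlands \cite{L} attached an Euler product $L(s,\pi,r)$ to an automorphic representation $\pi$ and a representation $r$ of the dual group. He conjectured that it is the standard $L$-function of an automorphic representation $r(\pi)$ of a general linear group. For holomorphic forms on $\GL(2)$ this is now a theorem of Newton and Thorne \cite{NT}. For a general Siegel modular form of degree two, even meromorphic continuation has been available for only a few $r$ of small dimension. Johnson-Leung and Roberts \cite{JR} constructed paramodular newforms from Hilbert modular forms and determined their degree four $L$-functions.

In this paper we treat every $r$, with no condition on weight or level. Almost all representations of $\Sp(4,\C)$ have repeated weights, so automorphy lifting theorems do not apply to them directly.

Let $\pi$ be a cuspidal automorphic representation of $\GL(4,\A)$ with trivial central character whose exterior square $L$-function has a pole at $s=1$. Its local parameters take values in $\Sp(4,\C)$. Let $S$ consist of $\infty$ and the ramified primes, and let $c_p$ be the Satake parameter at $p\notin S$. We call $\pi$ \emph{typical} if each non-zero polynomial class function on $\Sp(4,\C)$ vanishes at $c_p$ only for a set of primes of Dirichlet density zero.

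\begin{maintheorem}
Let $\pi$ be as above and let $r$ be an irreducible representation of $\Sp(4,\C)$.
\begin{enumerate}
\item The representation $\pi_p$ is tempered for every $p\notin S$.
\item The function $L^S(s,\pi,r)$ is meromorphic on $\C$, and
$$L^S(s,\pi,r)=\prod_{v\in S}\gamma(s,r\circ\pi_v)\cdot L^S(1-s,\pi,r).$$
\item If $\pi$ is typical, there is a cuspidal automorphic representation $r(\pi)$ of $\GL(\dim r,\A)$ with Satake parameter $r(c_p)$ at every $p\notin S$. In particular, $L^S(s,\pi,r)$ is entire for $r\neq1$, and the $c_p$ are equidistributed for the Haar measure of $\mathrm{USp}(4)$.
\end{enumerate}
\end{maintheorem}

By Arthur's classification \cite{GT}, a paramodular newform that is not a Gritsenko lift gives such a $\pi$. By the Chebotarev theorem, $\pi$ is typical whenever one of its Galois representations has Zariski dense image in $\GSp(4)$. This covers the abelian surfaces with geometric endomorphism ring $\Z$ that are proved modular in \cite{BCGP}. The lifts of \cite{JR} are not typical, and for them we obtain (2) but not (3).

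The proof has three parts. First, we show that certain tensor products of cohomological representations are automorphic. The chain of congruences and its auxiliary primes follow Khare and Wintenberger, Dieulefait \cite{D}, and Khare, Larsen and Savin \cite{KLS}. The closest earlier results are \cite{AD} and \cite{NT}. The lattice argument that closes the chain is an analogue of Mazur's proof that the spectrum of the Hecke algebra is connected \cite{M}. Second, we prove a converse theorem that requires only cohomological twists. It uses the Whittaker series of \cite{CPS} and the familiar localization of Poincar\'e series, and it yields all tensor products over $\Q$. Combined with Kim's exterior square \cite{K}, this makes $r(\pi)$ an integral combination of cuspidal representations. Third, we show that the combination has a single term, by recovering the Weyl character formula from positivity and Cohen's idempotent theorem. One published result, Thorne's lifting theorem, is used slightly beyond its stated hypotheses. The change is explained at (L3) in Section 5.

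Section 2 fixes notation, and Section 3 deduces the Main Theorem from Propositions \ref{regular}, \ref{converse} and \ref{rigid}. After the local results of Section 4, these are proved in Sections 5, 6 and 7.

\section{Notation and Definitions}
Let $\psi$ be the standard character of $\A/\Q$, composed with the trace when we work over a number field. We use the same symbol for a representation of a local $\GL(n)$ and its parameter. A \emph{family} over a number field $E$ is a collection $\Pi=(\Pi_w)$ of parameters of one dimension. We require that almost all are unramified, with Frobenius eigenvalues bounded by a fixed power of the norm of $w$, and that $\det\Pi$ is a Hecke character. Its \emph{functional equation} is the identity of meromorphic functions $L^S(s,\Pi)=\prod_{w\in S}\gamma(s,\Pi_w)L^S(1-s,\Pi^\vee)$.

Write $\Pi_w\approx\Sigma_w$ if $\gamma(s,\Pi_w\otimes Y)=\gamma(s,\Sigma_w\otimes Y)$ for all parameters $Y$. This relation respects sums and tensor products. At a finite place it says that the semisimplified representations of the Weil group agree.

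Let $E$ be a CM field. A representation $\tau$ of $\GL(m,\A_E)$ is \emph{polarized} if it is regular algebraic, conjugate self-dual and cuspidal. It is then tempered, and for each $\iota:\bar\Q_\ell\cong\C$ it has a Galois representation $\rho_\tau$ compatible with $\tau$ at all places \cite{Ca}. \emph{Weight zero} means Hodge--Tate weights $0,\dots,m-1$. Let $m$ and $t$ be primes, and let $w$ be a place, split over the maximal real subfield, with $E_w=\Q_q$ and $q$ of order $m$ modulo $t$. We say that $\tau$ has \emph{type $t$} at $w$ if $\tau_w$ is induced from a character of the unramified extension of degree $m$ that has order $t$ on inertia. For $\ell\neq q,t$, the reduction $\bar\rho_\tau$ is then irreducible at $w$, and a generator of tame inertia has distinct eigenvalues $\zeta_t^{q^i}$.

For $\ell$-adic representations $\rho,\rho'$ of the Galois group of a $p$-adic field, write $\rho\sim\rho'$ if their restrictions to some open subgroup lie on a common irreducible component of the lifting ring of the trivial representation. If $\ell=p$ we use the semistable lifting ring with fixed Hodge--Tate weights. The relation is preserved by tensoring with a fixed representation, potentially semistable if $\ell=p$. For potentially crystalline representations it is transitive and independent of lattices \cite[\S1.4]{BLGGT}.

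\section{Proof of the Main Theorem}
\begin{lemma}\label{compare}
Let $\Pi$ and $\Sigma$ be families over $\Q$ or an imaginary quadratic field that agree at almost all places. Suppose that all their twists by Hecke characters satisfy the functional equation. Then $\gamma(s,\Pi_w\otimes\chi_w)=\gamma(s,\Sigma_w\otimes\chi_w)$ for all $w$ and all characters $\chi_w$. For finite $w$, each character has the same multiplicity in the two semisimplifications.
\end{lemma}
\pf Twist by a character that is highly ramified at all bad finite places. Stability of $\gamma$-factors gives the equality at infinity. Leaving out one bad place gives it there. If $k(\nu)$ is the difference of the multiplicities of $\nu$, comparing zeros and poles gives $k(\nu)=k(\nu|\cdot|)$, so $k=0$. \qed

\begin{proposition}\label{tensor}
For isobaric $\pi,\pi'$ over $\Q$ there is an isobaric $\pi\boxtimes\pi'$, unramified wherever $\pi$ and $\pi'$ are, with $(\pi\boxtimes\pi')_v\approx\pi_v\otimes\pi'_v$ for all $v$.
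\end{proposition}
\pf First let $K$ be imaginary quadratic of discriminant less than $-4$. Let $\pi,\pi'$ be unitary cuspidal over $K$, of ranks $n,n'$, and ramified only at split primes. Choose primes $m_1>2nn'+3$ and $m_2>2nm_1$. Choose $t_i,q_i$ as in Proposition \ref{regular}, with $\pi,\pi'$ unramified above $q_1q_2$, and let $\mathcal T_1,\mathcal T_2$ be the sets defined there.

Fix $\tau_1\in\mathcal T_1$. For $\tau_2\in\mathcal T_2$ of sufficiently regular weight, $\tau_1\otimes\tau_2$ is cuspidal automorphic. By Rankin--Selberg theory, Proposition \ref{converse} applies to the family $\pi\otimes\tau_1$ and gives an isobaric $\Sigma$. Since $\tau_1$ is tempered, the partial $L$-function of $\Sigma\otimes\bar\Sigma$ converges for $\re s>1$. Hence the cuspidal constituents of $\Sigma$ are unitary, and both $\Sigma_w$ and $\pi_w\otimes\tau_{1,w}$ are generic with exponents less than $1/2$.

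Lemma \ref{compare} applies to $\Sigma$ and $\pi\otimes\tau_1$, and also to their tensor products with $\tau_2$. Let $w\nmid q_1q_2$ be split. By \cite{Sh} we can take $\tau_{2,w}$ to be a sum of unramified characters and an unramified twist of any given irreducible parameter of dimension at most $nm_1$. It follows that $\Sigma_w\approx\pi_w\otimes\tau_{1,w}$, and genericity makes them equal. At every other place $\pi'_w$ is a sum of characters. So $\Sigma\otimes\pi'$ and $\pi\otimes\tau_1\otimes\pi'$ have the same $\gamma$-factors everywhere and, by the bound on exponents, the same finite $L$-factors. Their $L$-function is entire, because $\pi'$ is unramified above $q_1$ while $\Sigma$ contains no character there.

Thus Proposition \ref{converse} applies to $\pi\otimes\pi'$ with the twists $\tau_1\in\mathcal T_1$. The same comparison shows that the resulting isobaric representation is $\approx\pi_w\otimes\pi'_w$ at infinity and at all split $w\nmid q_1q_2$. The construction extends to isobaric $\pi,\pi'$ by additivity.

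Now let $\pi,\pi'$ be over $\Q$. Apply this to their base changes to distinct fields $K_j$ split at the ramified primes and at the first $j$ primes, taking $q_1,q_2$ larger than these. The results agree over composita. By Ramakrishnan's descent criterion \cite[Appendix 1]{K}, almost all of them are base changes of one isobaric representation over $\Q$. It has the required properties at each finite prime. At infinity, use Lemma \ref{compare} over $\Q$ for characters $Y$, and over $K_j$ for induced $Y$. \qed

\medskip\noindent{\bf Proof of the Main Theorem:} By \cite{K,H}, $\wedge^2\pi$ is an isobaric sum of unitary cuspidal representations with the expected local parameters. Let $a$ and $b$ be the characters of the standard representation of $\Sp(4,\C)$ and its exterior square. The series $\sum(|a(c_p)|^2+|b(c_p)|^2)p^{-s}$ converges for $s>1$. So along some sequence of primes all eigenvalues of $c_p$ have absolute value $p^{o(1)}$. Evaluating central characters along this sequence shows that every cuspidal constituent of $\pi^{\boxtimes k}$ is unitary. The Jacquet--Shalika bound gives $|\alpha|^k<p^{1/2}$ for each eigenvalue $\alpha$ of $c_p$ and all $k$. This proves (1).

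Let $\B$ be the set of cuspidal constituents of all $\pi^{\boxtimes i}\boxtimes(\wedge^2\pi)^{\boxtimes j}$, and let $R=\Z[\B]$, a ring under $\boxtimes$. The representation ring of $\Sp(4,\C)$ is $A=\Z[a,b]$. Map it to $R$ by $a\mapsto\pi$ and $b\mapsto\wedge^2\pi$. If $r$ has image $\sum n_\sigma\sigma$, then $L^S(s,\pi,r)=\prod L^S(s,\sigma)^{n_\sigma}$, and likewise for each $\gamma$-factor. This proves (2).

For $x\in R$ let $x_p$ be the trace of its Satake parameter. By Rankin--Selberg theory, $\B$ is orthonormal for
\begin{equation}\label{inner}
\langle x,x'\rangle=\lim_{s\to1^+}\sum_p x_p\overline{x'_p}\,p^{-s}\Big/\sum_pp^{-s}.
\end{equation}
If $\pi$ is typical, Proposition \ref{rigid} says that this is the usual inner product on $A$. Hence $\sum n_\sigma^2=1$, and comparing dimensions shows that $r$ maps to an element of $\B$. Equidistribution follows from the non-vanishing of cuspidal $L$-functions on $\re s=1$. \qed

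\section{Local Results}
\begin{lemma}\label{connect}
Let $\rho,\rho'$ be $m$-dimensional $\ell$-adic representations of the Galois group of a $p$-adic field $k$, with the same semisimplified reduction and, if $\ell=p$, of weight zero. Then $\rho\sim\rho'$ in each of the following cases.
\begin{enumerate}
\item[(a)] Both are potentially unramified and $\ell\ne p$; or both are crystalline, $\ell=p>m$, and $k$ is unramified.
\item[(b)] Both correspond to unramified twists of the Steinberg representation.
\item[(c)] $k=\Q_\ell$, both have the same inertial type of type $t$, and $\ell$ is large in terms of $m$ and $t$.
\end{enumerate}
\end{lemma}
\pf Case (a) follows from the smoothness of the unramified and Fontaine--Laffaille lifting rings. In (b), after conjugation and unramified twists, both are upper triangular with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-m}$, where $\epsilon$ is cyclotomic. Such representations form an affine space, since $H^2(k,\bar\Q_\ell(j))=0$ for $j\ge2$, and they are semistable if $\ell=p$. After restriction to an open subgroup, $\rho$ and $\rho'$ therefore lie in one family over a closed disc, twists and conjugation included. This family is residually trivial on a smaller open subgroup.

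In (c), choose lattices with the same semisimple reduction. It suffices to show that its potentially crystalline lifting ring is geometrically irreducible. The type is about $\ell/t$-deep in its alcove. By \cite[Theorem 7.3.2(1)]{LLLM}, the ring is, up to formal variables, the completion of the local model $M(\eta,\nabla_{\bf a})$ at a torus-fixed point $z$. The vector ${\bf a}\in t^{-1}\Z^m$ records the exponents of the type, and lies in a finite set independent of $\ell$. We repeat the unibranch argument of \cite[\S3]{LLLM} with $\bf a$ fixed.

Replace $-\ell$ by a variable $u$. The chart at $z$ becomes an affine scheme $Y$, flat over $\Q[u]$, with smooth geometrically irreducible fibers over $u\ne0$. It has a $\mathbb G_m$-action that contracts it to $z$. After adjoining a root of $u$, its normalization $Y'$ has reduced fiber at $0$. The ring of $Y'$ is a non-negatively graded geometric domain with degree zero part $\Q$, so just one geometric point lies over $z$. These properties spread out over some $\Z[1/D]$. For $\ell\nmid D$, specialize $u$ to $-\ell$ in any sufficiently large ring of $\ell$-adic integers. Then $Y$ becomes the chart of the local model. Also $Y'$ is flat, with smooth generic fiber and reduced special fiber, so it remains the normalization. Hence the model is geometrically unibranch at $z$, and its completion is a domain. \qed

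\begin{lemma}\label{groups}
Let $m\ge5$ be prime and let $t\ne\ell$ be a prime, large in terms of $m$. Let $\Gamma\subset\GL(m,\bar\F_\ell)$ be finite, irreducible and primitive, and contain an element with eigenvalues $\zeta_t^{q^i}$, where $q$ has order $m$ modulo $t$. Then $\Gamma$ has a normal subgroup of index prime to $\ell$ that is conjugate to $\SL(m,\F)$ or $\SU(m,\F)$, and $|\F|$ tends to infinity with $t$.
\end{lemma}
\pf Normal abelian subgroups of $\Gamma$ are scalar. By \cite[Theorem 0.2]{LP}, a normal subgroup of bounded index is, modulo scalars, a product of simple groups of Lie type in characteristic $\ell$. It contains the given element. As $m$ is prime, there is one factor, and by Steinberg's theorems it acts through a Frobenius twist of a restricted representation of a simple algebraic group. There are finitely many possible weight systems. If the rank were less than $m-1$, we would get $\sum_{i<m}c_iq^i\equiv0\pmod t$ with bounded $c_i$, not all zero, and $\sum c_i=0$. Then $t$ would divide the non-zero resultant of $\sum c_iX^i$ and the $m$th cyclotomic polynomial. So the algebraic group is $\SL(m)$. The assertion about the index follows from the structure of the normalizer. \qed

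\section{Tensor products of polarized representations}
Let $K$ be imaginary quadratic of discriminant less than $-4$, and let $m_1\neq m_2$ be primes at least $5$. Put $b_0=(m_1m_2)^2+1$. Let $t_1\ne t_2$ be primes, large in terms of $m_1,m_2$ and unramified in $K$. Let $q_1\ne q_2$ be primes, large in terms of all these, that split in $K$ and are not $1$ modulo $m_1$ or $m_2$, with $q_i$ of order $m_i$ modulo $t_i$. Let $\mathcal T_i$ be the set of polarized representations of $\GL(m_i,\A_K)$ that have type $t_i$ at a fixed place above $q_i$ and are unramified above $q_{3-i}$.

\begin{proposition}\label{regular}
If $\tau_i\in\mathcal T_i$ and $\rho_{\tau_1}\otimes\rho_{\tau_2}$ has distinct Hodge--Tate weights, then $\tau_1\otimes\tau_2$ is cuspidal automorphic.
\end{proposition}

We use the following lifting theorems. In them, $\rho$ is a geometric, conjugate self-dual $\ell$-adic representation of odd dimension $n$ with distinct Hodge--Tate weights, over a CM field $E$ whose only roots of unity are $\pm1$. We assume that $\bar\rho$ is irreducible over $E(\zeta_\ell)$ and is the reduction of an automorphic $\rho'$.
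\begin{enumerate}
\item[(L1)] If $\ell>2n+2$ and $\rho,\rho'$ are potentially diagonalizable above $\ell$, then $\rho$ is automorphic \cite[Theorem 4.2.1]{BLGGT}.
\item[(L2)] Let $\ell>2n+2$ and let $\rho'$ be potentially diagonalizable above $\ell$. Prescribe lifts of $\bar\rho$ at a finite set of split places containing the ramified places and those above $\ell$, with the lifts above $\ell$ regular and potentially diagonalizable. Then there is an automorphic lift on the same local components, unramified elsewhere \cite[Theorem 4.4.1]{BLGGT}.
\item[(L3)] For any $\ell$, if $\bar\rho(G_{E(\zeta_\ell)})$ is adequate and $\rho\sim\rho'$ at every finite place, then $\rho$ is automorphic.
\end{enumerate}
After a solvable base change, (L3) is \cite[Theorem 5.1]{T} when the representations are potentially crystalline. We also need the semistable case. For this, run the same patching argument with Iwahori level at $\ell$ and Kisin's semistable ring in place of the crystalline one. The argument uses three properties of that ring. Its generic fiber is equidimensional of the same dimension as before \cite[Theorem 3.3.4]{Ki}. The Galois representations at the chosen level factor through it \cite{Ca}. Finally, an automorphic point is smooth, so lies on only one component \cite[Theorem D]{Al}.

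We also use two remarks on irreducibility. First, an irreducible $\bar\rho$ of prime dimension $m=m_i$ stays irreducible over $E(\zeta_\ell)$ unless it is induced from a subextension of degree $m$. This cannot happen if $\ell\not\equiv1\pmod m$ or if $\bar\rho$ is primitive. Nor can it happen in the following situation.
\begin{enumerate}
\item[($*$)] If $\ell>b_0$ is unramified in $E$ and $\rho$ is crystalline with weights in an interval of length less than $m_1m_2$, then inertia at $\ell$ fixes each line in any system of imprimitivity.
\end{enumerate}
Indeed, a cycle of length $k$ with $2\le k\le m$ would give two tame inertia characters whose ratio has order $k$. By Fontaine--Laffaille theory their exponents in $\Q/\Z$ differ by less than $m_1m_2/(\ell-1)<1/m$.

Second, let $V_1,V_2$ be irreducible of dimensions $m_1,m_2$. Suppose that for each $i$ some element has distinct eigenvalues on $V_i$ and is trivial on $V_{3-i}$. Then $V_1\otimes V_2$ is irreducible. For it is multiplicity free under the normal subgroup these elements generate, and its summands are permuted transitively since $m_1\ne m_2$. Below, inertia at places of type $t$ supplies such elements.

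\medskip\noindent{\bf Proof of Proposition \ref{regular}:} Call a pair \emph{good} if its tensor product is automorphic. By solvable descent we may replace $K$ by $KF$, with $F$ totally real, solvable and split at $q_1,q_2$. We take $F$ disjoint from $K(\zeta_{q_1-1})$, so that $KF$ has no new roots of unity. Choose $\tau_0\in\mathcal T_2$ with the same weight and inertial type above $q_2$ as $\tau_2$, induced from a character of a cyclic CM extension. Then $(\tau_1,\tau_0)$ is good. We show that $(\tau_1,\tau_2)$ is good as well.

\step{Changing the weight} Take a large prime $\ell_1$, split in $K$ and not $1$ modulo $m_1$ or $m_2$. Choose $F_1$ so that $KF_1/F_1$ is unramified at finite places. Require also that the places above $\ell_1$, and above the ramified primes other than $q_1,q_2$, split in $KF_1/F_1$ and have trivial $\bar\epsilon$ and $\bar\rho_{\tau_j}$. By (L2) and (L1), we may assume that the $\tau_j$ are unramified away from their type places, that $\tau_0,\tau_2$ have weight zero, and that the Hodge--Tate weights of $\tau_1$ have consecutive gaps $m_2$.

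\step{Adding Steinberg places} Take another such prime $\ell_2$. Let $E_0$ be the Galois closure of the field cut out by $\bar\epsilon$ and the three residual representations at $\ell_2$, and put $n_0=2[E_0:\Q]$. Let $\Sigma_0$ consist of the primes up to $b_0$ and the primes ramified in $KF_1$. By Kummer theory, adjoining $n$th roots of the elements of $\Sigma_0$ to $E_0(\mu_{2n},q_1^{1/n},q_2^{1/n})$ gives a subgroup of $(\Z/n)^{\Sigma_0}$ of index bounded independently of $n$. So for suitable $n$ there is a large prime $p_*$, split in that field, modulo which each $p\in\Sigma_0$ has order divisible by $n_0$ up to $n$th powers.

Let $F$ be the compositum of $F_1$ and the degree $n$ subfield of $\Q(\zeta_{p_*})$. Put $E=KF$ and $\Sigma=\Sigma_0\cup\{p_*\}$. Then $E$ is unramified outside $\Sigma$. The places above $\Sigma$ split in $E/F$, and $\bar\epsilon$ and the residual representations are trivial there. By (L2) and (L1), we may assume that each $\tau_j$ is an unramified twist of Steinberg at every place above $\Sigma$.

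\step{Adding a second type} Choose a finite set $\mathcal P$ of split places of $F$, prime to $q_1q_2$ and $\Sigma$, that generates the class group of the norm one torus of $E/F$. Fix $i$ and put $m=m_i$. Let $M/E$ be a finite Galois extension containing $\zeta_m$ and all extensions of degree $m$ unramified outside $\Sigma$. Let it also contain all numbers of degree $m$ over $E$ whose conjugates have absolute value one, which are units away from $\mathcal P$, and whose valuations above $\mathcal P$ lie in $[-1,1]$. There are finitely many of these.

For a large prime $t'$, the reductions $\bar\rho_{\tau_j}$ of rank $m$ at $t'$ are primitive. Otherwise ($*$) shows that one is induced from an everywhere unramified extension of degree $m$. There are finitely many such extensions. For each there is an inert place with non-zero Hecke eigenvalue, since the Steinberg places make the connected monodromy group irreducible. The prime $t'$ would divide the norm of one of these finitely many eigenvalues.

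Choose such a $t'=t'_i\equiv1\pmod m$, split in $K$ and large in terms of $M$. Lemma \ref{groups} applies at $t'$. Take $g\in G_E$ that moves $\zeta_m$, has order prime to $m$ on $M$, and has order $m$ on $\mu_{t'}$. Every coset of $\SL(m,\F)$ or $\SU(m,\F)$ in its normalizer contains a cyclic monomial matrix. Isomorphisms between the projective groups preserve regular elements of order $m$. So by Goursat's lemma we can alter $g$, without changing it on $M(\zeta_{t'})$, so that its eigenvalues in each residual representation of rank $m$ form a coset of $\mu_m$.

Let $w_i$ be a degree one place with Frobenius $g$ and very large residue characteristic $q'_i$. These residual representations have lifts of a common type $t'_i$ at $w_i$. By (L2) and (L1), we may assume that $\tau_1$ has type $t'_1$ at $w_1$, and that $\tau_0,\tau_2$ have the same inertial type, of type $t'_2$, at $w_2$.

\step{Congruences at every prime} Let $\mathcal F$ be the finite set of polarized $\tau$ of rank $m_2$ and weight zero over $E$ that have the same inertial types and Steinberg places as $\tau_2$. We claim that, for every $\ell$ and $\iota$, the goodness of $(\tau_1,\tau)$ depends only on $\bar\rho_\tau$. Lemma \ref{connect} covers every finite place, so by (L3) we need only check adequacy.

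Both $\bar\rho_{\tau_1}$ and $\bar\rho_\tau$ are irreducible, since at least one of their two types survives. If $\ell\in\Sigma$ they are primitive, since a system of imprimitivity would define a subextension of $M$ of degree $m_i$ in which $w_i$ is inert. If $\ell\notin\Sigma$, then for each of them either ($*$) applies or $\ell\not\equiv1\pmod{m_i}$. So the tensor product is irreducible over $E(\zeta_\ell)$. This gives adequacy for $\ell>b_0$ \cite[Proposition 2.1.2]{BLGGT}.

For $\ell\le b_0$, Lemma \ref{groups} gives a perfect normal subgroup $S_1\times S_2$ of index prime to $\ell$, with each $S_i$ special linear or special unitary over a large field. Its semisimple elements span the matrix algebra. Also $H^1(S_i,\mathfrak{gl}_{m_i})=H^2(S_i,\bar\F_\ell)=0$ by generic cohomology \cite{CPSK}. The K\"unneth formula gives the remaining vanishing needed for adequacy.

\step{The lattice argument} Let $G/F$ be a definite unitary group, quasi-split at the non-split finite places, attached to a division algebra of degree $m_2$ ramified exactly where $\tau_2$ is. Let $U$ be a maximal compact subgroup of its finite adelic points, hyperspecial at the other places. The inertial types give a character $\chi$ of $U$, through the residue fields of the local division algebras. By base change and descent \cite[\S3.3]{CHT}, \cite{La}, the Hecke eigensystems in the space of $(U,\chi)$-equivariant functions on $G(F)\backslash G(\A_F^\infty)$ are exactly those of $\mathcal F$.

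A non-central element of $G(F)$ generates a field of degree $m_2$ over $E$ with only one place above $w_2$. So it cannot be one of the numbers placed in $M$. This has two consequences for $\mathcal X=G(F)\backslash G(\A_F^\infty)/U$. Its stabilizers are $\pm1$, so our space has an orthonormal basis indexed by $\mathcal X$. Also, the first Hecke operator at each place of $\mathcal P$ has no multiple edges, so its matrix entry on each edge is a root of unity. By strong approximation, these edges connect $\mathcal X$.

Let $\mathbf e$ be the orthogonal projection onto the eigenspaces with $(\tau_1,\tau)$ good. Since Galois conjugates of polarized representations are automorphic, $\mathbf e$ is defined over a CM field. By the claim, at every prime it is a sum of idempotents of the completed integral Hecke algebra. So its entries are algebraic integers. The identity $\mathbf e_{xx}=\sum_y|\mathbf e_{xy}|^2$ holds in every embedding, and forces $\mathbf e$ to be diagonal with entries $0$ or $1$. As $\mathbf e$ commutes with the Hecke operators, it is scalar. It is non-zero because of $\tau_0$. Hence $(\tau_1,\tau_2)$ is good. \qed

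\section{A converse theorem}
\begin{proposition}\label{converse}
Let $\mathcal T$ be one of the sets $\mathcal T_i$, and write $m_i=2N+1$. Let $\Pi$ be a family over $K$ of dimension at most $N$ whose partial $L$-functions are meromorphic and do not vanish at $s=1$. Suppose that for all $\tau\in\mathcal T$ of sufficiently regular weight, the finite part of $L(s,\tau\otimes\Pi)$ is entire, grows at most exponentially in vertical strips, and satisfies the functional equation. Then there is an isobaric $\Sigma$ with $\Sigma_w=\Pi_w$ for almost all $w$, including every split $w\nmid q_1q_2$ above a prime where $\Pi$ is unramified.
\end{proposition}

Adding trivial characters, we may assume that $\dim\Pi=N$. They can be removed from $\Sigma$ at the end, because only trivial constituents give its partial $L$-function a pole at $s=1$. We realize $\Pi_w$ as an induced representation of Langlands type, and write $\lambda$ for its Whittaker functional.

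\subsection*{Zeta integrals}
Let $G$ be the unitary group of $X\oplus Ke\oplus X^-$, where $X=K^N$ and $X^-$ are isotropic and in duality. Let $H$ be the stabilizer of $e$. Let $U$ be the unipotent radical of the stabilizer of $X$, and write $ue=e+x(u)$ for $u\in U$. Write $\m(a)$ for the Levi element attached to $a\in\GL(X)$, and put $P=\GL(X)\ltimes U$. Let $N_G,N_H$ be maximal unipotent subgroups. The generic character is $\psi(e_Nx(u))$ on $U$, where $e_N=(0,\dots,0,1)$.

A \emph{section} is a $\Pi_v$-valued function on $(U\cap H)\backslash H$ with $f_s(\m(a)h)=|\det a|^{s+(N-1)/2}\Pi_v(a)f_s(h)$. For a Whittaker function $W$ of a generic representation $\tau_v$ of $G(\Q_v)$, put
$$Z_v(W,f_s)=\int_{N_H\backslash H}W(h)\lambda(f_s(h))\,dh.$$
These integrals are not all zero, and for unramified data they equal $L(s,\tau_v\otimes\Pi_v)/L(2s,\Pi_v,\mathrm{As})$ \cite{BS}. They satisfy a functional equation under an intertwining operator $f_s\mapsto\tilde f_{1-s}$, which takes values in sections for the conjugate dual of $\Pi_v$. At finite places the factor is $\omega_{\tau_v}(-1)^N\gamma(s,\tau_v\otimes\Pi_v)$, up to a factor independent of $\tau_v$ that we absorb in the operator \cite[Theorem 1.2]{CW}. Reducible $\Pi_v$ are covered by continuation in the inducing parameters. Generic cusp forms on $G$ transfer to $\GL(2N+1,\A_K)$, preserving these factors \cite{KK,CPSS}.

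At a split prime, $Z_v/L(s,\tau_v\otimes\Pi_v)$ is entire. Indeed, $Z_v$ is a finite sum of integrals over two copies of $\GL(N)$. Give each copy its own variable $s$. In each variable the integral is one of Jacquet, Piatetski-Shapiro and Shalika.

\subsection*{Test data}
Let $p,p'\nmid q_1q_2$ be distinct split primes where $\Pi$ is unramified, with $p$ arbitrary. Let $S\not\ni p$ be a finite set of places containing $\infty,p',q_1,q_2$, the ramified primes, and enough primes to generate the class group. We will choose $\kappa>0$ small, then $\sigma$ large, then $A$ large. The constants $B,C,\sigma_0$ below are independent of these choices. We define $\Phi=\otimes\Phi_v$ on $G(\A)$ and $f_s=\otimes f_{v,s}$ as follows.
\begin{itemize}
\item Outside $S\cup\{p\}$, take the unit element and the spherical section times $L(2s,\Pi_v,\mathrm{As})$. Normalize $\tilde f$ in the same way.
\item At $\infty$, let $\Phi_\infty(y)=\langle D(y)w,w'\rangle$, with $w$ a finite vector and $w'$ a smooth vector. Here $D$ is a generic discrete series so regular that its smooth coefficients are $O(\|y\|^{-A})$. The integrals $Z_\infty$ then converge on the strip $1-\sigma\le\re s\le\sigma$.
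\item At $q_1,q_2$, take $\Phi_v$ in the ideal of $C_c^\infty(G(\Q_v))$ that imposes the local condition of $\mathcal T$.
\item At $p'$, take $\tilde f$ compactly supported in the open Bruhat cell with $\lambda(f_s(1))\not\equiv0$. Let $\Phi_{p'}$ be the characteristic function of a small open subgroup.
\item At the remaining primes of $S$, let $\Phi_v$ project onto Howe vectors of high level, and let $f_s$ be supported near $P\cap H$. Then $Z_v(W,f_s)$ is a non-zero constant times $W(1)$.
\item At $p$, let $Q$ and $T$ be powers of $p$ with $T$ a square and $T\le Q$, and let $x\in X(\Z_p)$. Let $\Phi_p$ be the characteristic function of $u_xJ_Q$, where $u_x\in U(\Z_p)$ has $x(u_x)=x$ and $J_Q$ is the principal congruence subgroup. Let $f_p$ be supported on $(P\cap H)(J_T\cap H)$ and equal to the spherical vector on $J_T\cap H$. Up to a factor $T^{O(|\re s|+1)}$, it is the right translate of a fixed section by a central element of $\GL(X)$ of size $T^{O(1)}$.
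\end{itemize}
Put $W_{\Phi_v}(g)=\int_{N_G}\Phi_v(ng)\psi^{-1}(n)\,dn$. We arrange that $Z_v(W_{\Phi_v},f_s)\not\equiv0$ for $v\in S$. At $\infty$ this uses that such integrals give the Whittaker model of $D$. At $q_1,q_2$ it follows by truncating a Whittaker function of a representation with the prescribed local condition.

Multiply the sections by fixed functions of $s$ to remove their poles in the strip. We need not know the archimedean proportionality factor. It is fixed, and is a quotient of holomorphic functions of at most exponential growth in the strip. After rescaling $f_\infty$ and $\tilde f_\infty$ by such functions, we may take it to be $\omega_D(-1)^N\gamma(s,D\otimes\Pi_\infty)$.

The Poincar\'e series $\varphi(g)=\sum_{\gamma\in G(\Q)}\Phi(\gamma g)$ is a finite sum of cusp forms, and the generic ones transfer to elements of $\mathcal T$. Let $Z(\varphi,f_s)$ be the adelic integral formed from its Whittaker coefficient. By the hypothesis and our local choices, it continues holomorphically to the strip. For $\eta$ holomorphic on the strip and $O(e^{-|s|^2})$, shifting the contour gives
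\begin{equation}\label{shift}
\int_{(\sigma)}Z(\varphi,f_s)\eta(s)\,ds=\int_{(1-\sigma)}Z(\varphi,\tilde f_{1-s})\eta(s)\,ds.
\end{equation}

\subsection*{The main term}
For a row vector $\xi\in K^N$ and $u\in\Pi$, put
$$\mathcal U(\xi;u)=\sum_{\delta}\lambda(\Pi(\delta)u),$$
where $\delta$ runs over matrices in $\GL(N,K)$ with last row $\xi$, modulo upper unipotent matrices. This is the Whittaker series of \cite{CPS}. The gauge estimate gives $\mathcal U(\xi;u)\ll\hgt(\xi)^B$, continuously in $u$. Moreover $\mathcal U(\xi;\Pi(\delta)u)=\mathcal U(\xi\delta;u)$ for rational $\delta$, and $\mathcal U(c\xi;u)=\mathcal U(\xi;u)$ for $c\in K^\times$. For $z\in K_S^N$ define
$$v(z)=\int_{(\sigma)}\eta(s)L^{S\cup\{p\}}(2s,\Pi,\mathrm{As})\int_{(U\cap H)\backslash H}\int_U\Phi_S(uh)\psi^{-1}(zx(u))f_{S,s}(h)\,du\,dh\,ds,$$
where the groups are taken over $\Q_S$, and tensor this with the spherical vector outside $S$. Then $v$ is a continuously differentiable function with values in $\Pi$. Unfolding shows that the terms $\gamma\in P(\Q)$ contribute to the left side of (\ref{shift}) a constant $\gg Q^{-C}$ times
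\begin{equation}\label{main}
\sum_{\xi\in Q^{-1}\mathcal O_K[1/S]^N}F(\xi)\psi_p(-\xi x),\qquad F(\xi)=\mathcal U(\xi;v(\xi)).
\end{equation}

\begin{lemma}\label{minor}
For each $\kappa>0$, if $\sigma$ and $A$ are large, then (\ref{main}) is $O(Q^{-1})$ unless $|x-r|_p\ll Q^{\kappa-1}$ for some $r\in X$ of height $\ll Q^\kappa$. The implied constant is bounded by continuous seminorms of $w'$ and $\eta$.
\end{lemma}
\pf Let $\varphi_1$ be a subsum of $\varphi$ that is left invariant under $N_G(\Q)$. For $g=n\m(a)k$ with $n\in N_G(\A)$ and $k$ in the maximal compact subgroup of $H(\A)$, put $\Delta(g)=|\det a|$. For diagonal $a$, the Whittaker coefficient of $\varphi_1$ vanishes unless the simple roots of $a$ have denominators $O(Q^C)$. Integration by parts gives decay in their archimedean components. Hence, for a fixed $\sigma_0$ and $\re s=\sigma$,
\begin{equation}\label{gauge}
|Z(\varphi_1,f_s)|\ll e^{O(|s|)}Q^B\sup_{g,\mathcal D}\Delta(g)^{\sigma-\sigma_0}|\mathcal D\varphi_1(g)|.
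\end{equation}
Here $g$ runs over $N_G(\A)\cdot\mathrm{supp}f$, and $\mathcal D$ over a fixed finite set of differential operators.

If $y=\gamma g$ lies in the support of $\Phi$, the rational subspace $\gamma X=yg^{-1}X$ has height $\ll\|y_\infty\|^C\Delta(g)^{-1}$. The terms with $\|y_\infty\|\ge Y$ sum to $O(Y^{C-A})$, uniformly in $g$. So if every contributing $\gamma X$ has height $\gg\mathcal H$, the supremum in (\ref{gauge}) is $O(\mathcal H^{\sigma_0-\sigma})$ for large $A$.

On the left of (\ref{shift}), the data at $p$ give $\gamma X\equiv X\pmod T$. So either $\gamma X=X$ or its height is $\gg T$. In the first case $\gamma$ acts on $X^\perp/X$ by a number of norm one and bounded denominator that is $1$ modulo $Q$. Thus $\gamma\in P(\Q)$ for large $Q$. The other terms contribute $O(Q^BT^{\sigma_0-\sigma})$.

On the right, move the translation at $p$ from $\tilde f$ to $\varphi$. This does not change $ye$, and costs a factor $T^{C\sigma}$ in the same estimates. The data at $p'$ give $\gamma X\cap X^\perp=0$, so there is a unique $r\in X$ with $e+r\perp\gamma X$. Also $ye\perp\gamma X$ and $ye\equiv e+x\pmod Q$. If $\gamma X$ has height at most $\mathcal H$, Cramer's rule gives $\hgt(r)\ll\mathcal H^C$ and $|x-r|_p\ll\mathcal H^C/Q$. Take $\mathcal H=Q^{\kappa/C}$ and $T\asymp\mathcal H^{1/(2C+1)}$. For $x$ not excluded in the statement, the right side is then $O(Q^BT^{C\sigma}\mathcal H^{\sigma_0-\sigma})$. Both errors are smaller than any given power of $Q$ when $\sigma$ is large. \qed

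\begin{lemma}\label{continuous}
If $\kappa$ is small, $F$ extends continuously to $K_S^N$. On compact sets it is bounded by continuous seminorms of $w'$ and $\eta$.
\end{lemma}
\pf Left convolution of $\Phi_S$ along $U$ preserves our conditions and multiplies $v$ by any desired smooth cutoff. Identify $K^N$ with $\Q^{2N}$. We may then assume that $F$ is supported well inside a box that injects into $\Q_S^{2N}/\Z[1/S]^{2N}$. Fourier inversion in Lemma \ref{minor} gives, for $\xi\in Q^{-1}\Z[1/S]^{2N}$ in this box,
\begin{equation}\label{fourier}
F(\xi)=\sum_jc_j\psi_S(-\xi r_j)\theta_j(\xi)+O(Q^{-1}).
\end{equation}
There are $O(Q^{C\kappa})$ terms, $c_j\ll Q^B$, $\hgt(r_j)\ll Q^\kappa$, and each $\theta_j$ is a character of order $\ll Q^{2\kappa}$. Put $F_Q(z)=\sum c_j\psi_S(-zr_j)$.

Let $\varepsilon=1/(8B)$, and let $\xi$ be any rational point of a slightly smaller box, of height at most $Q^\varepsilon$ and with denominator $d$. Then (\ref{fourier}) applies to $c\xi$ for $c$ near $1$ in the lattice $\mathcal L=(d/Q)\Z[1/S]$ of $\Q_S$. Put $\alpha_j(c)=\theta_j(c\xi)$.

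Define $\omega$ on $\Q_S$ as a product. At finite places take the normalized characteristic function of a ball whose radius is a small multiple of $Q^{-\kappa}$. At infinity take $Q^{1/2}\omega_0(Q^{1/2}c)$, where $\hat\omega_0\in C_c^\infty(\R)$ is $1$ near $0$. For a character $\alpha$ of $\mathcal L$ of order $\ll Q^{4\kappa}$, Poisson summation gives
$$\mathrm{covol}(\mathcal L)\sum_{c\in\mathcal L}\omega(c-1)\alpha(c)\psi_S(-c\xi r_j)=\delta_{\alpha,1}\,\psi_S(-\xi r_j).$$
This is because non-zero frequencies have $S$-adic norm $\gg Q^{1-\varepsilon-4\kappa}$, while the support of $\hat\omega$ has size $\ll Q^{1/2+|S|\kappa}$.

The terms with $|c-1|_\infty>Q^{-1/3}$ are negligible. For the others, homogeneity gives $F(c\xi)=\mathcal U(\xi;v(c\xi))=F(\xi)+O(Q^{\varepsilon B-1/3})$. Averaging (\ref{fourier}) against $\omega(c-1)\bar\alpha(c)$, we get
$$\sum_{j:\,\alpha_j=\alpha}c_j\psi_S(-\xi r_j)=\delta_{\alpha,1}F(\xi)+O(Q^{-1/5}).$$
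Summing over $\alpha\in\{\alpha_j\}\cup\{1\}$ gives $F_Q(\xi)=F(\xi)+O(Q^{-1/10})$.

The difference $F_Q-F_{pQ}$ is constant on balls of radius $\asymp Q^{-\kappa}$ at the finite places. Over each such ball, the points of height at most $Q^\varepsilon$ contain a real grid of mesh $\ll Q^{|S|\kappa-\varepsilon/2}$. Its $k$th derivatives are $O(Q^{B+C\kappa+k\kappa})$. Polynomial interpolation of large fixed order shows that $F_Q-F_{pQ}=O(Q^{-1/10})$ on a neighborhood of the support. So $F_Q$ converges uniformly there to an extension of $F$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{converse}:} For $g\in\GL(N,\A_K)$ put $F^g(\xi)=\mathcal U(\xi;\Pi(g)v(\xi g_S))$. If $g\in\GL(N,K_S)$, this arises by translating $\Phi_S$ on the left by $\m(g)$ and multiplying $\eta$ by a power of $|\det g|$. So it extends continuously. The same holds for all $g$, because $F^{\delta g}(\xi)=F^g(\xi\delta)$ for rational $\delta$. Hence
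$$\Psi(g)=F^g(e_Ng_S^{-1})$$
is a continuous function on $\GL(N,K)\backslash\GL(N,\A_K)$. It is a Hecke eigenfunction outside $S$ with the eigenvalues of $\Pi$. On the mirabolic subgroup it is the Whittaker series of $v(e_N)$, which is non-zero for suitable $\eta$. By homogeneity and continuity it has the central character of $\Pi$. We may therefore bound it with $e_Ng_\infty^{-1}$ on the unit sphere and the finite part of $g$ in a finite set. Lemma \ref{continuous} then shows that it has moderate growth. Smooth it on the right at infinity.

Take a minimal parabolic along which the constant term of $\Psi$ is non-zero. That constant term is cuspidal. Pairing a translate of it with a cusp form in some $\sigma_1\otimes\dots\otimes\sigma_k$ gives a non-zero continuous function on the split center $\R^k$. For $w\nmid S$, the Hecke algebra of the Levi subgroup is finite over that of $\GL(N)$. So the translates of this function by $(\log\mathrm Nw)\Z^k$ span a finite-dimensional space. Using two residue characteristics, so do all its translates, and their span contains an exponential. The corresponding twists of the $\sigma_j$ have an isobaric sum that agrees with $\Pi$ outside $S$, in particular above $p$. It is unique, so it is independent of $p$. \qed

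\section{The Weyl character formula from positivity}
Keep $A$, $R$, $\B$ and (\ref{inner}) from Section 3. The structure constants of $R$ are non-negative. Multiplication by $x$ is bounded, and its adjoint is multiplication by the conjugate $\bar x$. Let $\mathbb T$ be the maximal torus of $\mathrm{USp}(4)$, with coordinates $z=(z_1,z_2)$, character group $\Lambda$ and Weyl group $W$. Thus $A=\Z[\Lambda]^W$. Put $m_\lambda=\sum_{w\in W}z^{w\lambda}$.

\begin{proposition}\label{rigid}
If $\pi$ is typical, then $\langle\chi,1\rangle=\int_{\mathrm{USp}(4)}\chi$ for all $\chi\in A$.
\end{proposition}
\pf Each $x_p$ is bounded in $p$, so a non-zero $x\in R$ has $x_p\ne0$ on a set of positive upper density. Hence $R$ is a torsion-free $A$-module.

\step{Formal characters} The Satake parameter of $\sigma\in\B$ consists of the values at $c_p$ of some of the weights of a monomial $a^ib^j$. Any finite set of weights takes distinct values at $c_p$ outside a set of density zero. A diagonal argument therefore produces $A$-algebra homomorphisms $y:R\to\Z[\Lambda]$, compatible with conjugation, such that each $y(\sigma)$ is non-zero with non-negative coefficients. Let $Y$ be the set of all such homomorphisms. It is $W$-stable, and no non-zero element of $R$ is killed by all of $Y$.

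Since $\|m_\lambda\|\le8$, the monomials $a^ib^j$ with $i+j\le k$ have $O(k^2)$ constituents in all. So $R$ has finite rank over $A$. It follows that $Y$ is finite and $R\otimes_A\Q(\Lambda)=\Q(\Lambda)^Y$.

\step{Densities} For $x\in R$, let $\mu_x$ be the $W$-invariant measure on $\mathbb T$ with $\int\chi\,d\mu_x=\langle x\chi,1\rangle$ for $\chi\in A$. Then $|\mu_x|\le\sup_p|x_p|\cdot\mu_1$, and the Fourier coefficients of $8\mu_x$ are the integers $\langle x,m_\lambda\rangle$. By Cohen's theorem \cite{Co}, an integer-valued Fourier--Stieltjes transform is a finite integral combination of characteristic functions of cosets. So $8\mu_x=\mathcal S(x)\,dz+\nu_x$, where $\mathcal S(x)\in\Z[\Lambda]$ and $\nu_x$ is supported on a finite union $\mathcal Z$ of proper closed subgroups, independent of $x$.

The functional $x\mapsto\nu_x(\mathbb T)$ is integer-valued and bounded on $R$. So it equals $\langle x,x_0\rangle$ for some $x_0\in R$. Any element of $A$ vanishing on $\mathcal Z$ kills $x_0$, so $x_0=0$ and every $\nu_x$ vanishes.

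The map $\mathcal S$ is $A$-linear, $\mathcal S(x\bar x)$ is non-negative and non-zero for $x\ne0$, and $\|\mathcal S(x)\|_{L^2}\ll\|x\|$. Therefore
$$\mathcal S(x)=\sum_{y\in Y}P_y\,y(x),$$
with non-zero rational functions $P_y$ that are non-negative on $\mathbb T$ and satisfy $P_{wy}=wP_y$. Choose $\beta_1=1,\beta_2,\dots\in\B$ forming a basis of $R$ over the fraction field of $A$. By non-degeneracy, there is a non-zero $Q\in A$ such that each $Q\,y(x)$ is a fixed $\Z[\Lambda]$-linear combination of the $\mathcal S(x\beta_k)$.

\step{Clusters} For $\sigma\in\B$, the polynomials $\mathcal S(\sigma\beta_k)$ have bounded norm. If $z^\lambda$ occurs in one of them, then $\sigma$ occurs in $\bar\beta_km_\lambda$. By positivity, the Newton polygon of every $y(\sigma)$ then lies within a bounded distance of the convex hull of $W\lambda$. So does that of every $\mathcal S(\sigma\beta_{k'})$. This holds for each such $\lambda$, so all of them lie within a bounded distance of one orbit $W\lambda(\sigma)$, with $\lambda(\sigma)$ dominant. Hence
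$$Q\,y(\sigma)=\sum_{w\in W}f_{y,w,\sigma}\,z^{w\lambda(\sigma)},$$
where the Laurent polynomials $f_{y,w,\sigma}$ lie in a fixed finite set. Call $\sigma$ \emph{deep} if $\lambda(\sigma)$ is far from the walls. Say that a deep $\sigma$ \emph{belongs} to $y$ if $f_{y,1,\sigma}\ne0$.

We claim that a sufficiently deep $\sigma$ belongs to only one $y$. Fix a generic positive real point $z_0$ in the open dominant chamber. The characters $\phi_y(x)=y(x)(z_0)$ are distinct and positive on $\B$. The number $\phi_y(\sigma)z_0^{-\lambda(\sigma)}$ is $\asymp1$ if $\sigma$ belongs to $y$, and otherwise tends to $0$ with the depth.

Suppose that $\sigma$ belongs to $y\neq y'$. After interchanging them, choose $\beta\in\B$ with $\theta=\phi_{y'}(\beta)/\phi_y(\beta)<1$. Some constituent $\sigma_1$ of $\beta\sigma$ has
$$\phi_{y'}(\sigma_1)/\phi_y(\sigma_1)\le\theta\,\phi_{y'}(\sigma)/\phi_y(\sigma).$$
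Since $\sigma$ occurs in $\bar\beta\sigma_1$, passing to $\sigma_1$ changes $\phi_y$ and $\phi_{y'}$ by bounded factors and $\lambda$ by a bounded amount. So $\sigma_1$ also belongs to both. Iterating a large fixed number of times contradicts $\phi_{y'}/\phi_y\asymp1$. This proves the claim.

\step{The character formula} Since $y(\sigma)\ne0$ for every $y$, a deep $\sigma$ belongs to some element of each $W$-orbit in $Y$. So $Y$ is a single orbit. Fix $y$, with stabilizer $W_1$, and put $P=P_y$. If $\sigma$ belongs to $y$, the claim gives
$$y(\sigma)=\sum_{w\in W_1}w(c_\sigma z^{\lambda(\sigma)}),\qquad\mathcal S(\sigma)=\sum_{w\in W}w(Pc_\sigma z^{\lambda(\sigma)}),$$
where $c_\sigma=f_{y,1,\sigma}/Q$. Clearing denominators and comparing the terms near $\lambda(\sigma)$ shows that $Pc_\sigma\in\Z[\Lambda]$. Increasing the depth, we may assume that each $c_\sigma$ recurs at arbitrarily large depth.

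Let $c,c'$ be two of these functions. Apply the Riemann--Lebesgue lemma to $\|\sigma\|=1$, first away from the poles. It shows that $P|c|^2$ is integrable, with integral $1$. Next, the coefficient of $z^{\lambda(\sigma)-\lambda(\sigma')+\nu}$ in $\mathcal S(\sigma\bar\sigma')$ tends to the $\nu$th Fourier coefficient of $Pc\bar c'$, as $\sigma'$ becomes deep and $\sigma$ much deeper. So $Pc\bar c'$ has integer Fourier coefficients, and is a Laurent polynomial. A non-negative integral Laurent polynomial with constant term $1$ equals $1$. Thus $P|c|^2=1$, and $Pc\bar c'$ has absolute value one and is a signed monomial.

Put $g=1/c=P\bar c\in\Z[\Lambda]$. Then $P=|g|^2$, and every deep $\sigma$ belonging to $y$ has
\begin{equation}\label{weyl}
y(\sigma)=\pm\sum_{w\in W_1}w(z^{\mu(\sigma)}/g)
\end{equation}
for some $\mu(\sigma)\in\Lambda$. Expand a deep $m_\lambda$ in the basis $\B$, apply $y$, and compare the terms near $\lambda$. This shows that $gz^\lambda$ is a combination of the $z^{\mu(\sigma)}$, so every sufficiently deep $\mu$ occurs.

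The sum in (\ref{weyl}) is therefore a Laurent polynomial for all deep $\mu$. Deep monomials span all jets along any finite orbit. Hence $1/g$ has poles only on curves fixed by reflections in $W_1$, and these poles are simple. Up to a constant and a monomial, $g$ is a product of distinct factors from the two classes
$$\{1\pm z_1,\ 1\pm z_2\}\qquad\text{and}\qquad\{1-z_1z_2,\ 1-z_1/z_2\}.$$
On $A$, the functional $\langle\,\cdot\,,1\rangle$ is the expectation $\mathbb E$ for the probability measure proportional to $|g|^2dz$.

\step{Identifying the denominator} Put $u=z_1+z_1^{-1}$ and $v=z_2+z_2^{-1}$, so that $a=u+v$ and $b=uv+2$. As $\pi$ is cuspidal and symplectic, we have $\mathbb Ea=0$ and $\mathbb Ea^2=\mathbb Eb=1$. That is,
$$\mathbb E(u+v)=0,\qquad\mathbb E(uv)=-1,\qquad\mathbb E(u^2+v^2)=3.$$
Suppose that $g$ has no factor of the second class. Then $u$ and $v$ are independent, and the first two moments of each are $(0,2)$, $(\pm1,2)$ or $(0,1)$. So $\mathbb E(uv)=-1$ forces $\mathbb E(u^2+v^2)=4$. If $g$ has only factors of the second class, then $\mathbb E(uv)=-1$ forces exactly one, and again $\mathbb E(u^2+v^2)=4$.

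So both classes occur, and $W_1=W$. The density is then proportional to $(u-v)^2h(u)h(v)$, where $h(u)$ is $2-u$, $2+u$ or $4-u^2$. The first two give $\mathbb E(u+v)=\mp1$. The third is the Weyl measure. \qed

\end{document}
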